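\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\e}{\bm{e}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Rational approximation on submanifolds of spheres]{Quantitative rational approximation on submanifolds of spheres}
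\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the intrinsic rational approximations to almost every point of an arbitrary nondegenerate submanifold of $\Sph^n$. For every non-increasing approximating function the error term obeys a law of the iterated logarithm. This extends and sharpens the counting theorem of Alam and Ghosh \cite{AG}. We also obtain Khintchine's theorem on submanifolds of spheres.
\end{abstract}

\maketitle

\section{Introduction}

This paper counts the rational points of the unit sphere $\Sph^n\subseteq\R^{n+1}$ that lie close to a typical point of a curve, or of any other nondegenerate submanifold, of $\Sph^n$. Approximation by rational points of the sphere itself is called intrinsic. Kleinbock and Merrill \cite{KMe} proved intrinsic versions of the theorems of Dirichlet and Khintchine; see \cite{FKMS} for other quadrics. Beresnevich, Ghosh, Simmons and Velani \cite{BGSV} began the corresponding theory on submanifolds, in the wider setting of Kleinian groups. They proved extremality and proposed a Khintchine-type theorem as the next goal.

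Throughout, $n\ge1$, vectors carry the Euclidean norm, and a rational point of $\Sph^n$ is written $\bm p/q$ with $(\bm p,q)\in\Z^{n+2}$ primitive. For $\psi:[1,\infty)\to(0,\infty)$ and $\alpha\in\Sph^n$, let $N_{T,\psi}(\alpha)$ be the number of rational points of $\Sph^n$ with
\begin{equation}\label{eq:ineq}
\Big|\alpha-\frac{\bm p}{q}\Big|<\frac{\psi(q)}{q},\qquad 1\le q<\cosh T.
\end{equation}
The expected number of solutions is
\[
\Psi(T):=\eta_n\int_1^{\cosh T}\psi(q)^n\,\frac{dq}{q},
\]
with the constant $\eta_n>0$ of \eqref{eq:volume}. Our starting point is the following result.

\begin{theorem}[Alam and Ghosh \cite{AG}]\label{thm:AG}
If $\psi\equiv c$ is constant, then $N_{T,\psi}(\alpha)/T\to\eta_nc^n$ for a.e.\ $\alpha\in\Sph^n$.
\end{theorem}

A $C^\infty$ submanifold $\cM\subseteq\Sph^n$ is \emph{nondegenerate} if, at almost every point, the partial derivatives of positive order of a local parametrization span $\R^{n+1}$. This is the usual notion from \cite{KM98}. Examples are $\Sph^n$ itself and every connected analytic submanifold that lies in no proper subsphere. On $\cM$, ``almost every'' refers to its Riemannian volume. We prove:

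\begin{theorem}\label{thm:main}
Let $\cM\subseteq\Sph^n$ be nondegenerate, let $\psi$ be non-increasing, and put $c=\lim_{q\to\infty}\psi(q)$. If $\Psi$ is bounded, then so is $N_{T,\psi}(\alpha)$, for a.e.\ $\alpha\in\cM$. Otherwise, for a.e.\ $\alpha\in\cM$ and for both signs,
\begin{equation}\label{eq:LIL}
\limsup_{T\to\infty}\ \pm\frac{N_{T,\psi}(\alpha)-\Psi(T)}{\sqrt{2\Psi(T)\log\log\Psi(T)}}=\varsigma(c).
\end{equation}
Here $0<\varsigma(c)<\infty$ depends only on $n$ and $c$, and $\varsigma(0)=1$.
\end{theorem}

In particular Theorem \ref{thm:AG} holds almost everywhere on $\cM$, in the form
\[
N_{T,c}(\alpha)=\eta_nc^nT+O\big(\sqrt{T\log\log T}\big),
\]
and this error term cannot be improved. For the zero-one law, less monotonicity is needed.

\begin{theorem}\label{thm:Kh}
Let $\cM\subseteq\Sph^n$ be nondegenerate and let $\varphi:[1,\infty)\to(0,\infty)$ be non-increasing. For a.e.\ $\alpha\in\cM$, the inequality $|\alpha-\bm p/q|<\varphi(q)$ has finitely or infinitely many solutions $\bm p/q\in\Sph^n$ according as $\sum_q q^{n-1}\varphi(q)^n$ converges or diverges.
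\end{theorem}

The earlier refinements of Theorem \ref{thm:AG} concern $\cM=\Sph^n$. Ouaggag \cite{O} obtained an error term for constant $\psi$, and later a central limit theorem for $n\ge3$; see \cite{GO} for references and for extreme value laws. Kelmer and Yu \cite{KY1,KY2} treat general approximating functions, with error $O(\Psi^{\vartheta}\log\Psi)$ for an exponent $\frac{n+3}{n+4}\le\vartheta<1$. Their asymptotic formula also allows $\psi$ to be unbounded, a range in which we prove only Theorem \ref{thm:Kh}. For approximation on manifolds by \emph{all} rational points of the ambient space, Khintchine's theorem was completed in \cite{BY,BD}.

Nondegeneracy cannot be omitted. If $n\ge2$ and $\psi(q)=(1+\log q)^{-1/(n-1)}$, then $\Psi$ is bounded, but \eqref{eq:ineq} has unboundedly many solutions for a.e.\ point of the equator $\Sph^{n-1}$.

The works on $\Sph^n$ rely on averaging over a whole horosphere or over the whole space of lattices. On a curve we need an exponential rate in Shah's equidistribution theorem for expanding curves \cite{Sh1,Sh2}, and we prove one for smooth curves (Theorem \ref{thm:equi}). The proof has three stages: a closing argument, growth of dimension, and an application of the spectral gap in the spirit of Venkatesh \cite{V}. This plan is due to Lindenstrauss, Mohammadi and Wang \cite{LMW}, whose results cover the group that occurs for $n=2$; see also \cite{Y2,BH,Lin}. B\'enard, He and Zhang \cite{BHZ} used it to prove Khintchine's theorem on fractals. In the second stage we use no projection theorem. We pass instead to a configuration of least entropy, and study it by the geometry of circles and by sumset inequalities for entropy \cite{KV,Tao}. The counting theorems then follow from martingale estimates.

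\section{Main results}\label{sec:main}

We use the light-cone model of \cite{KMe,AG}. Let $\bm u_1,\dots,\bm u_{n+2}$ be the standard basis of $\R^{n+2}$, let $\cQ(x)=x_1^2+\dots+x_{n+1}^2-x_{n+2}^2$, and let $\langle\cdot,\cdot\rangle$ be its bilinear form. The sign $\perp$ refers to this form. Put
\[
\mathscr L=\{q(\beta,1):q>0,\ \beta\in\Sph^n\},\quad G=\mathrm{SO}(\cQ)^\circ,\quad \Gamma=G\cap\mathrm{SL}_{n+2}(\Z),\quad X=G/\Gamma .
\]
Let $\mathfrak g$ be the Lie algebra of $G$ and $\mu$ the invariant probability measure on $X$. The operator norm satisfies $\|g^{-1}\|=\|g\|$ on $G$.

Let $\Lambda_0$ be the set of primitive integer points of $\mathscr L$. A point $x=g\Gamma$ defines the \emph{lattice} $\Lambda_x=g\Lambda_0$. Siegel's formula \cite[Theorem 4.1]{AG} states that
\[
\int_X\sum_{v\in\Lambda_x}\chi(v)\,d\mu(x)=\int_{\mathscr L}\chi\,d\lambda\qquad(\chi\in L^1(\lambda)),
\]
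where $d\lambda$ is a positive multiple of $q^{n-1}dq\,d\beta$. We define $\eta_n$ by
\begin{equation}\label{eq:volume}
\lambda\{q(\beta,1):q_1\le q<q_2,\ |\beta-\alpha|<\rho(q)\}=\eta_n\int_{q_1}^{q_2}q^{n-1}\rho(q)^n\big(1+O(\rho(q)^2)\big)\,dq .
\end{equation}
If $v=q(\beta,1)$ and $v'=q'(\beta',1)$ are distinct points of a lattice, then $\langle v,v'\rangle$ is a negative integer. Hence
\begin{equation}\label{eq:sep}
|v-v'|^2\ge\cQ(v-v')=qq'|\beta-\beta'|^2\ge2 .
\end{equation}
So the number of lattice points in a bounded set is bounded independently of the lattice.

\subsection{Counting for general lattices}
For a lattice $\Delta$, let $N_{T,\psi}(\alpha;\Delta)$ be the number of $(\bm p,q)\in\Delta$ satisfying \eqref{eq:ineq}.

\begin{theorem}\label{thm:lat}
Let $\cM\subseteq\Sph^n$ be nondegenerate and let $\Delta$ be a lattice. Suppose that $\psi$ is bounded and $\psi(q)/q$ is non-increasing. The following hold for a.e.\ $\alpha\in\cM$.
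\begin{enumerate}
\item[(i)] If $\Psi$ is bounded, so is $N_{T,\psi}(\alpha;\Delta)$.
\item[(ii)] If $\Psi\to\infty$, then $N_{T,\psi}(\alpha;\Delta)=\Psi+O(\Psi^{1/2}\log^{3/2+\varepsilon}\Psi)$ for all $\varepsilon>0$.
\item[(iii)] If $\Psi\to\infty$ and $\psi$ is non-increasing, then \eqref{eq:LIL} holds for $N_{T,\psi}(\alpha;\Delta)$.
\end{enumerate}
\end{theorem}

\subsection{Expanding curves}
Write $x_\pm=x_{n+2}\pm x_{n+1}$ and $\e=\bm u_{n+1}+\bm u_{n+2}$. Let $a_t$ and $u_r=\exp(rU)$ be the elements of $G$ that fix $x_2,\dots,x_n$ and act on $(x_+,x_1,x_-)$ with images
\[
(e^{-t}x_+,\ x_1,\ e^tx_-)\qquad\text{and}\qquad(x_+,\ x_1+rx_+,\ x_-+2rx_1+r^2x_+).
\]
Then $a_tu_ra_{-t}=u_{e^tr}$ and $U\e=2\bm u_1$. Both elements lie in $H=\mathrm{SO}(V_0)^\circ$, where $V_0=\operatorname{span}(\bm u_1,\bm u_{n+1},\bm u_{n+2})$. The group $H$ acts trivially on $V_0^\perp$.

For a smooth function $f$ on $X$, let $\cS(f)$ and $\cS_2(f)$ be the sums of the $L^\infty$ norms and of the $L^2$ norms of its derivatives of order at most $\ell$ along a basis of $\mathfrak g$. For suitable $\ell\ge1$ and $\delta\in(0,1/4)$ we have exponential mixing \cite[\S3]{KM99}:
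\begin{equation}\label{eq:mix}
|\mu(f_1\cdot f_2\circ g)-\mu(f_1)\mu(f_2)|\ll\|g\|^{-\delta}\cS_2(f_1)\cS_2(f_2).
\end{equation}

Call a smooth curve $g:[0,1]\to G$ \emph{admissible} if
\begin{itemize}
\item $g'(s)g(s)^{-1}\e=vU\e$ for a constant $v>0$, and
\item at every $s$, the vector $g(s)^{-1}\e$ and its derivatives span $\R^{n+2}$.
\end{itemize}
For $\theta\ge0$, let $\cD_\theta$ be the partition of $[0,1)$ into $2^{\lceil\theta/\log2\rceil}$ equal intervals. These partitions are nested.

\begin{theorem}\label{thm:equi}
For every admissible curve $g$ there is $\kappa>0$ such that, for all $0\le\theta\le t$ and all smooth $f$,
\[
\big\|\E\big[f(a_tg(\cdot)\Gamma)\mid\cD_\theta\big]-\mu(f)\big\|_{L^1[0,1]}\ll_g\cS(f)\,e^{-\kappa(t-\theta)} .
\]
\end{theorem}

The proof occupies \S\S\ref{sec:nondiv}--\ref{sec:equi}, where $g$ is fixed. It uses compactness and gives no value of $\kappa$. Replacing $g$ by $a_{-\log v}g$, we assume there that $v=1$. The element $g'g^{-1}-U$ annihilates $\e$, so it is not expanded by $a_t$. Thus $r\mapsto a_tg(s+re^{-t})$ has logarithmic derivative $U+O(e^{-t})$. Integrating and conjugating by $a_\tau$, we get for $t,\tau\ge0$ and $0\le r\le1$
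\begin{equation}\label{eq:markov}
a_{t+\tau}\,g(s+re^{-t})=\big(1+O(e^{2\tau-t})\big)\,a_\tau u_r\,a_tg(s).
\end{equation}

\section{Non-divergence along the curve}\label{sec:nondiv}

Let $\fw$ be the space of traceless matrices of size $n+2$, with the Hilbert--Schmidt norm, and let $\fw_\Z$ be its integer points. The group $G$ acts by $g\cdot B=gBg^{-1}$ and fixes no nonzero vector. Let $W$ be an exterior power of $\fw$. For $w\in W$, let $w_{\ge i}$ be its projection to the sum of the eigenspaces on which $a_t$ acts by $e^{kt}$ with $k\ge i$. The weights $k$ are integers. The next two lemmas are a quantitative form of the linear algebra in \cite{Sh1,Y1}.

\begin{lemma}\label{lem:two}
Let $\rho\ge2$ and $\|g_1\|,\|g_2\|\le\rho$, and suppose that the vectors $v_k=g_k^{-1}\e$ make an angle at least $1/\rho$. Let $v_1\wedge v_2\in\mathfrak g$ be the map $x\mapsto\langle v_2,x\rangle v_1-\langle v_1,x\rangle v_2$. Then for $w\in W$
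\[
|w|\le\rho^{O(1)}\max_{k=1,2}|(g_kw)_{\ge0}|,\qquad |(v_1\wedge v_2)w|\le\rho^{O(1)}\max_{k=1,2}|(g_kw)_{\ge1}| .
\]
\end{lemma}

\begin{proof}
Let $\e^*=\bm u_{n+2}-\bm u_{n+1}$. Choose $h\in G$ of norm $\rho^{O(1)}$ with $hv_1\in\R\e$ and $hv_2\in\R\e^*$. The element $hg_1^{-1}$ fixes the line $\R\e$, so it preserves the sum of the weight spaces of weight less than $i$. Hence $|(hw)_{\ge i}|\le\rho^{O(1)}|(g_1w)_{\ge i}|$. Using a rotation that exchanges $\e$ and $\e^*$, we get in the same way $|(hw)_{\le-i}|\le\rho^{O(1)}|(g_2w)_{\ge i}|$. The case $i=0$ is the first claim. The case $i=1$ gives the second, because $\e\wedge\e^*$ is a multiple of the generator of $a_t$ and so kills the vectors of weight zero.
\end{proof}

\begin{lemma}\label{lem:growth}
There is $A_0\ge1$ such that $|Yw|\ll|J|^{-A_0}\sup_{s\in J}|(g(s)w)_{\ge1}|$ for all intervals $J\subseteq[0,1]$, all $w\in W$ and all unit vectors $Y\in\mathfrak g$.
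\end{lemma}

\begin{proof}
Put $v(s)=g(s)^{-1}\e$. By compactness, for some $l$ its derivatives of order at most $l$ span $\R^{n+2}$ at every point. By Taylor's formula $\sup_J|\phi(v(s))|\gg|J|^l$ for every unit linear form $\phi$. We can therefore choose $s_1,\dots,s_{n+2}\in J$ successively so that $|\det(v(s_i))|\gg|J|^{l(n+2)}$. Then $Y$ is a combination of the $v(s_i)\wedge v(s_k)$ with coefficients $\ll|J|^{-O(1)}$. Apply Lemma \ref{lem:two} to each pair.
\end{proof}

\begin{proposition}\label{prop:nondiv}
There are $A\ge1$ and $\kappa_0>0$ such that the following holds for $R\ge2$ and $t,\tau\ge A\log R$. The set of $s$ for which some nonzero $B\in\fw_\Z$ satisfies
\[
|a_tg(s)\cdot B|\le R\qquad\text{and}\qquad|a_{t+\tau}g(s)\cdot B|\le R
\]
has measure $\ll R^{-\kappa_0}$.
\end{proposition}

\begin{proof}
Put $k=\dim\fw$. We use this case of \cite[Theorem 5.2]{KM98}. Let $h:3^kJ\to\mathrm{GL}(\fw)$ be polynomial of degree at most $N$, and suppose that $\sup_J|h(s)w|\ge1$ for every nonzero decomposable $w\in\bigwedge^i\fw_\Z$ and every $i$. Then the set of $s\in J$ for which $h(s)\fw_\Z$ has a nonzero vector shorter than $\varepsilon$ has measure $\ll_{n,N}\varepsilon^{\kappa_0}|J|$, where $\kappa_0=\kappa_0(n,N)>0$.

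Take $A=8k$. We may assume that $R$, and hence $t$, is large. Let $D_R$ act by $R^{2k}$ on the positive weight spaces of $\fw$ and by $R^{-2}$ on the others. For $B$ as in the statement, $|(a_tg(s)\cdot B)_{\ge1}|\le R^{1-A}$, so $|D_Ra_tg(s)\cdot B|\le2/R$.

Cut $[0,1]$ into intervals $J$ of length $\asymp e^{-t/(2A_0)}$. On $J$, replace the operator $g(s)$ on $\fw$ by its Taylor polynomial $p(s)$ of degree $\lceil12A_0\rceil$ at the midpoint. This is invertible on $3^kJ$, and the error on $J$ is $O(e^{-6t})$. The condition number of $D_Ra_t$ is at most $e^{5t}$. So on $J$
\[
h(s):=D_Ra_tp(s)=(1+O(e^{-t}))D_Ra_tg(s).
\]
It remains to check that $\sup_J|D_Ra_tg(s)w|\ge2$ for each $w$ as above.

If $w$ is fixed by $G$, it represents an invariant subspace of $\fw$. This subspace contains a positive weight, so $|D_Ra_tg(s)w|=|D_Rw|\ge R^2|w|\ge 2$. Otherwise $Yw$ is a nonzero integer vector for some $Y$ in an integral basis of $\mathfrak g$. By Lemma \ref{lem:growth} the supremum is then $\gg R^{-2k}e^t|J|^{A_0}\gg e^{t/4}$.
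\end{proof}

Put $\hgt(x)=\min\{\|g\|:g\Gamma=x\}$. By reduction theory \cite{Bo}, $g\cdot\fw_\Z$ contains a nonzero vector of norm $\ll\hgt(g\Gamma)^{-1}$. Since $a_\tau$ expands $\fw$ by at most $e^{2\tau}$, Proposition \ref{prop:nondiv}, applied with a small power of $R$, gives $\kappa_1>0$ with
\begin{equation}\label{eq:height}
|\{s:\hgt(a_tg(s)\Gamma)\ge R\}|\ll R^{-\kappa_1}\qquad(t\ge\log R\ge 0).
\end{equation}

\section{Non-concentration near subspheres}\label{sec:noncon}

For $s\in[0,1)$, let $J_\theta\in\cD_\theta$ be the interval containing $s$, let $s_\theta$ be its left endpoint, and put $r_\theta=e^\theta(s-s_\theta)\in[0,1]$. Choose $\gamma_\theta\in\Gamma$, depending only on $J_\theta$, so that
\[
\bar g_\theta=a_\theta g(s_\theta)\gamma_\theta
\]
has least norm. By \eqref{eq:markov}, $\|\bar g_\theta\|$ satisfies the tail bound \eqref{eq:height}. Let $\Pi_\theta=\bar g_\theta^{-1}V_0$. The null lines of $\Pi_\theta$ form a circle in $\Sph^n$, with M\"obius parametrization $r\mapsto(u_r\bar g_\theta)^{-1}\R\e$. Let $\xi_\theta$ be the point of this circle with parameter $r_\theta$. We identify $\xi\in\Sph^n$ with $(\xi,1)\in\mathscr L$.

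Fix a nonprincipal ultrafilter on $\mathbb N$. Until the end of \S\ref{sec:equi}, objects are sequences whose index is suppressed. Limits and $o(\cdot)$ are taken along the ultrafilter, and inequalities are asserted for a set of indices belonging to it. Let $L\to\infty$ and $T/L\to\infty$.

\begin{proposition}\label{prop:noncon}
For every $\varepsilon>0$ there is $\varepsilon'>0$ such that, for all linear hyperplanes $\Sigma\subseteq\R^{n+2}$,
\[
|\{s:\dist(\xi_T,\Sigma)\le e^{-\varepsilon L}\}|\le e^{-\varepsilon'L}.
\]
\end{proposition}

\begin{proof}
Consider the ring of real sequences of absolute value at most $e^{o(L)}$. Divide it by the ideal of those that are at most $e^{-aL}$ for some $a>0$. The quotient $\K$ is an ordered field. Integer sequences of size at most $e^{o(L)}$ embed in $\K$; let $\mathbb F$ be their field of fractions. A sequence of subspaces of $\R^{n+2}$ reduces to a subspace of $\K^{n+2}$ of the same dimension, as one sees from orthonormal bases.

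Call a subspace $P\subseteq\K^{n+2}$ \emph{charged} if there are sets $E\subseteq[0,1)$ with $|E|\ge e^{-o(L)}$ such that $\Pi_T(s)$ reduces into $P$ for every sequence $s\in E$. By \eqref{eq:height}, any set of measure $e^{-o(L)}$ has a subset of at least half its measure on which $\|\bar g_T\|\le e^{o(L)}$ uniformly. We always pass to such a subset.

Suppose that the proposition fails. Then there are $\Sigma$ and $E$, with $|E|\ge e^{-o(L)}$, such that $\dist(\xi_T,\Sigma)\le e^{-\varepsilon L}$ on $E$. Discard the intervals of $\cD_T$ in which $E$ has relative measure less than $|E|/2$. Each remaining interval contains three points of $E$ whose parameters $r_T$ are $e^{-o(L)}$-separated. Their vectors $\xi_T$ span $\Pi_T$ over $\K$. So the reduction of $\Sigma$ is charged.

Let $P$ be a charged subspace of least dimension, with its sets $E$. Then $0\ne P\ne\K^{n+2}$. We shall contradict Proposition \ref{prop:nondiv}.

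\emph{An integer matrix.} The space $P$ contains a vector $\bar g_T^{-1}\bm u_{n+2}$, on whose orthogonal complement $\cQ$ is positive definite. So $\cQ|_P$ is nondegenerate, and there is a $\cQ$-orthogonal projection onto $P$. It is not scalar. It commutes with the group $\Gamma_P$ of sequences $\gamma\in\Gamma$ with $\|\gamma\|\le e^{o(L)}$ and $\gamma P=P$. Thus the linear system
\[
\operatorname{tr}B=0,\qquad B\gamma=\gamma B\quad(\gamma\in\Gamma_P)
\]
has a nonzero solution over $\K$. Its coefficients lie in $\mathbb F$, so it has one over $\mathbb F$. Clearing denominators gives a nonzero $B\in\fw_\Z$ with $|B|\le e^{o(L)}$ that commutes with $\Gamma_P$.

Choose $m\to\infty$ with $m=o(L)$ so that $|B|\le e^m$, $|E|\ge e^{-m}$, and $\|\bar g_T\|\le e^m$ on $E$. Put $\tau=\sqrt{mL}$, so that $m=o(\tau)$ and $\tau=o(L)$.

\emph{Elements of $\Gamma_P$.} Let $s,\tilde s\in E$ lie in the same interval of $\cD_{T-\tau}$. Put $y=a_{T-\tau}g(s_{T-\tau})$ and $r=e^{T-\tau}(s_T-s_{T-\tau})$, and define $\tilde r$ likewise. By \eqref{eq:markov},
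\begin{equation}\label{eq:branch}
\bar g_T(s)=(1+O(e^{-T/2}))\,a_\tau u_r\,y\,\gamma_T(s),
\end{equation}
and similarly for $\tilde s$. Hence $\gamma(s,\tilde s):=\gamma_T(s)^{-1}\gamma_T(\tilde s)$ has norm at most $e^{3\tau}$, and over $\K$ it equals $\bar g_T(s)^{-1}u_{e^\tau(r-\tilde r)}\bar g_T(\tilde s)$. So over $\K$ it maps $\Pi_T(\tilde s)$ to $\Pi_T(s)$.

For $\gamma\in\Gamma$, let $E_\gamma$ be the set of $s\in E$ with $\gamma(s,\tilde s)=\gamma$ for some such $\tilde s$. At most $e^{N\tau}$ of these sets are nonempty, where $N=4(n+2)^2$. Call $\gamma$ \emph{popular} if $|E_\gamma|\ge e^{-(N+1)\tau}$. For any sequence of popular elements $\gamma$, the sets $E_\gamma$ show that $P\cap\gamma P$ is charged. By minimality $\gamma\in\Gamma_P$. Therefore all popular elements commute with $B$.

\emph{The contradiction.} Remove from $E$ the sets $E_\gamma$ with $\gamma$ unpopular, and the intervals of $\cD_{T-\tau}$ in which $E$ has relative measure less than $e^{-m}/4$. The remainder $E'$ has measure at least $e^{-m}/2$. For $s\in E'$ there is $\tilde s\in E$ in the same interval with $|r-\tilde r|\gg e^{-m}$, and $\gamma(s,\tilde s)$ commutes with $B$. Thus
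\[
B':=\gamma_T(s)\cdot B=\gamma_T(\tilde s)\cdot B\in\fw_\Z\smallsetminus\{0\}.
\]
By \eqref{eq:branch}, both $a_\tau u_ry\cdot B'$ and $a_\tau u_{\tilde r}y\cdot B'$ have norm $\ll e^{3m}$. The first inequality of Lemma \ref{lem:two}, with $g_1=u_r$ and $g_2=u_{\tilde r}$, gives $|y\cdot B'|\le e^{O(m)}$. By \eqref{eq:markov}, both $a_{T-\tau}g(s)\cdot B'$ and $a_Tg(s)\cdot B'$ have norm at most $e^{O(m)}$. Proposition \ref{prop:nondiv} with $R=e^{\tau/A}$ now gives $|E'|\ll e^{-\kappa_0\tau/A}$. This is impossible, because $m=o(\tau)$.
\end{proof}

\section{The entropy of the circles}\label{sec:entropy}

A \emph{system} is a sequence of triples $(L,T,E)$ with $L\to\infty$, $T/L\to\infty$, and $E\subseteq[0,1)$ of measure at least $e^{-o(L)}$. Given a system, we choose $s$ uniformly at random in $E$.

For a random vector $Z$, let $[Z]_\sigma$ be a nearest point of the grid of mesh $e^{-\sigma L}$. A subspace is identified with its Euclidean projection matrix. All vectors and elements of $\Gamma$ whose entropy we take have norm at most $e^{CL}$, for a constant $C$, with probability tending to $1$. We give them a fixed value when this bound fails, so each takes $e^{O(L)}$ values. With $\mathsf H$ denoting Shannon entropy, put
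\[
h(Y\mid Y')=\lim\mathsf H(Y\mid Y')/L,\qquad d(t,\sigma)=h\big([\Pi_{T+tL}]_\sigma\big)\quad(t\in\R,\ \sigma>0).
\]
The Grassmannian of $3$-dimensional subspaces has dimension $3(n-1)$. The aim of this section is to show that $\Pi_T$ has full entropy.

\begin{proposition}\label{prop:full}
Every system satisfies $d(0,1)\ge3(n-1)$.
\end{proposition}

There is nothing to prove for $n=1$, so let $n\ge2$.

\subsection{Conventions}
The function $h$ satisfies the chain rule and all Shannon inequalities. We say that $Y'$ \emph{determines} $Y$ if $h(Y\mid Y')=0$. This holds if, on an event of probability tending to $1$, the variable $Y$ takes $e^{o(L)}$ values on each fibre of $Y'$. We write $Z\lesssim Z'$ if $Z\le e^{o(L)}Z'$ on such an event, with a deterministic $o(L)$. When two outcomes are compared, both are taken from this event.

Fix $t$ and drop the index $\theta=T+tL$ from $J,r,\bar g,\Pi,\xi$. By \eqref{eq:height}, $\|\bar g\|\lesssim1$. The law of $s$ has density at most $e^{o(L)}$, hence relative entropy $o(L)$ with respect to Lebesgue measure. The chain rule for relative entropy gives $h([r]_\sigma\mid J)=\sigma$, and so
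\begin{equation}\label{eq:free}
h([\xi]_\sigma\mid J)=\sigma .
\end{equation}
Superscripts denote copies that are conditionally independent given $J$. The relative measure of $E$ in $J$ is $\gtrsim1$, so $|r^i-r^k|\gtrsim1$ for $i\ne k$. Consequently $\xi^1,\xi^2,\xi^3$ is a basis of $\Pi$ in which unit vectors have coefficients $\lesssim1$.

\subsection{One step of the flow}
Let $0<\tau\le\sigma/2$. Put $\Pi'=\Pi_{\theta+\tau L}$, $\gamma=\gamma_\theta^{-1}\gamma_{\theta+\tau L}$ and $Y=(\gamma,[\Pi']_\sigma)$.

\begin{lemma}\label{lem:step}
We have
\begin{align}
h^+:=h(Y\mid[\Pi]_\sigma)&\ge\tau+\tfrac13\big(d(t,\sigma+\tau)-d(t,\sigma)\big),\label{eq:fwd}\\
h^-:=h(\gamma,[\Pi]_\sigma\mid[\Pi']_\sigma)&\le\tau+\tfrac13\big(d(t,\sigma)-d(t,\sigma-\tau)\big).\label{eq:bwd}
\end{align}
\end{lemma}

\begin{proof}
Put $g_*=a_{\tau L}u_r\bar g$. By \eqref{eq:markov}, $g_*\gamma=(1+O(e^{-T/2}))u_{r'}\bar g_{\theta+\tau L}$ with $r'\in[0,1]$. So $\|g_*\gamma\|\lesssim1$, and $\gamma^{-1}\Pi$ is within $e^{-T/3}$ of $\Pi'$. Applying $\gamma=(u_r\bar g)^{-1}a_{-\tau L}(g_*\gamma)$ to $\bm u_{n+2}$, we see that the direction of $\gamma\bm u_{n+2}$ is within $\lesssim e^{-\tau L}$ of that of $\xi$. Thus $\gamma$ determines $[\xi]_\tau$.

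Compare two outcomes with the same $Y$, marking the second with a tilde. For $x\in\Pi$, the distance from $x$ to $\tilde\Pi$ is comparable, up to a factor $e^{o(L)}$, to the $V_0^\perp$-component of $\tilde g_*x$, because $H$ acts trivially on $V_0^\perp$. Therefore
\[
\dist(x,\tilde\Pi)\lesssim\dist(\gamma^{-1}x,\gamma^{-1}\tilde\Pi)\lesssim e^{-\sigma L}|\gamma^{-1}x|\lesssim e^{-\sigma L}|g_*x| .
\]
For a unit vector $x$ this gives
\begin{equation}\label{eq:flag}
\dist(x,\tilde\Pi)\lesssim
\begin{cases}
e^{-(\sigma+\tau)L}&\text{if }x\in\R\xi,\\
e^{-\sigma L}&\text{if }x\in\Pi\cap\xi^\perp,\\
e^{-(\sigma-\tau)L}&\text{if }x\in\Pi.
\end{cases}
\end{equation}

\emph{Proof of \eqref{eq:fwd}.} By the first case of \eqref{eq:flag}, the triple $(Y^1,Y^2,Y^3)$ determines $[\Pi]_{\sigma+\tau}$. Also $h(Y\mid J)\ge\tau$ by \eqref{eq:free}. Since $\Pi$ is a function of $J$,
\begin{align*}
3h^+\ge h(Y^1,Y^2,Y^3\mid[\Pi]_\sigma)&\ge h([\Pi]_{\sigma+\tau}\mid[\Pi]_\sigma)+h(Y^1,Y^2,Y^3\mid J)\\
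&\ge d(t,\sigma+\tau)-d(t,\sigma)+3\tau .
\end{align*}

\emph{Proof of \eqref{eq:bwd}.} Regard $o=\bm u_{n+2}$ as the base point of hyperbolic space. The point $\gamma^{-1}o$ is within distance $o(L)$ of $\gamma^{-1}\bar g^{-1}o$. The latter lies on the hyperbolic plane of $\gamma^{-1}\Pi$, within distance $\tau L+o(L)$ of $o$. As $\sigma\ge\tau$, the value of $[\Pi']_\sigma$ confines $\gamma^{-1}o$ to the $o(L)$-neighbourhood of one two-dimensional disc of radius $\tau L+o(L)$. This set is covered by $e^{\tau L+o(L)}$ balls of radius $o(L)$. Each ball accounts for $e^{o(L)}$ elements of $\Gamma$, since two of them satisfy $\|\gamma\tilde\gamma^{-1}\|\le e^{o(L)}$. Thus $h(\gamma\mid[\Pi']_\sigma)\le\tau$, and it remains to show that
\begin{equation}\label{eq:han}
3h([\Pi]_\sigma\mid Y)\le d(t,\sigma)-d(t,\sigma-\tau).
\end{equation}

Put $Z=[\Pi]_{\sigma-\tau}$. By \eqref{eq:flag}, $Y$ determines $Z$. Let $g_Z$ have least norm among the values of $\bar g$ with the given $Z$. Then $\|g_Z\|\lesssim1$, and $g_Z\Pi$ is the graph of a linear map $w:V_0\to V_0^\perp$ with
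\[
\|w\|\lesssim e^{-(\sigma-\tau)L}\le e^{-\tau L}.
\]
Given $Z$, the variables $[w]_\sigma$ and $[\Pi]_\sigma$ determine each other.

Fix an $e^{-\tau L}$-net, with $O(e^{\tau L})$ points, in the circle of unit vectors of $V_0\cap\mathscr L$. Let $\zeta^i$ be its point nearest to the direction of $g_Z\xi^i$; the distance is $\lesssim e^{-\tau L}$. Then $Y^i$ determines $\zeta^i$, and $h(\zeta^i)=h(\zeta^i\mid J)=\tau$. Hence
\[
h(\zeta^2,\zeta^3)\le2\tau=h(\zeta^2,\zeta^3\mid J,Y^1).
\]
So conditioning on $\zeta^2,\zeta^3$ does not change entropies of functions of $(J,Y^1)$. With $\zeta=(\zeta^1,\zeta^2,\zeta^3)$ we get
\begin{equation}\label{eq:cond}
h([\Pi]_\sigma\mid Y^1)=h([w]_\sigma\mid Y^1,Z,\zeta).
\end{equation}

Compare two outcomes with the same $(Y^1,Z,\zeta)$. By the second case of \eqref{eq:flag}, $w-\tilde w$ has norm $\lesssim e^{-\sigma L}$ on the projection of $g_Z(\Pi\cap(\xi^1)^\perp)$ to $V_0$. This plane is within $\lesssim e^{-\tau L}$ of $V_0\cap(\zeta^1)^\perp$, and $\|w-\tilde w\|\lesssim e^{-(\sigma-\tau)L}$. So $w-\tilde w$ has norm $\lesssim e^{-\sigma L}$ on $V_0\cap(\zeta^1)^\perp$ too.

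For $\{i,k,l\}=\{1,2,3\}$, let $p_i\in V_0$ be a unit vector $\cQ$-orthogonal to $\zeta^k$ and $\zeta^l$, and put $w_i=[wp_i]_\sigma$. The $\zeta^i$ are at mutual distances $\gtrsim1$, so $|\det(p_1,p_2,p_3)|\gtrsim1$. Given $(Z,\zeta)$, the triple $(w_1,w_2,w_3)$ and $[w]_\sigma$ therefore determine each other, and we have just seen that $Y^1$ determines $w_2$ and $w_3$. By \eqref{eq:cond},
\[
h([\Pi]_\sigma\mid Y)\le h(w_1\mid w_2,w_3,Z,\zeta).
\]
Add this to the two symmetric inequalities. By the chain rule, the sum of the right sides is at most $h(w_1,w_2,w_3\mid Z,\zeta)\le h([\Pi]_\sigma\mid Z)$. This is \eqref{eq:han}.
\end{proof}

Computing $h(\gamma,[\Pi]_\sigma,[\Pi']_\sigma)$ in two ways gives
\begin{equation}\label{eq:balance}
d(t,\sigma)+h^+=d(t+\tau,\sigma)+h^- .
\end{equation}
With Lemma \ref{lem:step} we obtain, for $0<\tau\le\sigma/2$,
\begin{equation}\label{eq:heat}
d(t+\tau,\sigma)\ge\tfrac13\big(d(t,\sigma-\tau)+d(t,\sigma)+d(t,\sigma+\tau)\big).
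\end{equation}

\subsection{A system of least entropy}
Let $D_k$ be the infimum of $\mathsf H([\Pi_T]_1)/L$ over single triples with $L\ge k$, $T\ge kL$ and $|E|\ge e^{-L/k}$. These numbers are bounded and non-decreasing; let $D$ be their limit. If $(L,T,E)$ is a system, so is $(\sigma L,T+tL,E)$. Hence every system satisfies $d(t,\sigma)\ge D\sigma$. Taking a nearly optimal triple for each $k$ gives a system with $d(0,1)=D$. We work with this system, and must prove that $D\ge3(n-1)$.

\begin{lemma}\label{lem:extremal}
At $t=-2$ we have $h([\Pi]_1)=D$ and $h([\xi]_1)\le1+D/3$.
\end{lemma}

\begin{proof}
Suppose that $d(t,\sigma)=D\sigma$ at some point $(t,\sigma)$. By \eqref{eq:heat}, the same equality holds at $(t-\tau,\sigma)$ and $(t-\tau,\sigma\pm\tau)$ for $0<\tau\le\sigma/2$. Starting from $(0,1)$, we get $d(t,\sigma)=D\sigma$ for all $t\le-1$ and $0<\sigma\le1$.

Cut $[-2,-1]$ into $N\ge2$ steps of length $\tau=1/N$, and take $\sigma=2\tau$. By \eqref{eq:balance} and \eqref{eq:bwd}, each step has $h^+=h^-\le\tau(1+D/3)$. By the chain rule, the $N$ elements $\gamma$ of these steps have joint entropy at most $2D\tau+1+D/3$. Their product is the element $\gamma$ for the single step from $-2$ to $-1$. As in the first paragraph of the proof of Lemma \ref{lem:step}, it determines $[\xi]_1$ at $t=-2$. Let $N\to\infty$.
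\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:full}]
Work at $t=-2$. Inside $h$, all vectors are now rounded with $\sigma=1$, and we omit the brackets. Put $b=h(\xi)$. By Lemma \ref{lem:extremal} it suffices to prove that $b\ge n$.

\emph{Step 1: three collinear points.} Take four copies $\xi^0,\dots,\xi^3$. Any three of them determine $\Pi$, so by \eqref{eq:free} and Lemma \ref{lem:extremal} their joint entropy is at least $D+3\ge3b$. It therefore equals $3b$. Consider the cross-ratio
\[
\nu=\frac{(r^3-r^1)(r^2-r^0)}{(r^2-r^1)(r^3-r^0)} .
\]
The numbers $|\nu|^{\pm1}$ and $|1-\nu|^{\pm1}$ are $\lesssim1$, so $h(\nu)\le1$. Given $J$ and any three of the $\xi^i$, the variable $\nu$ and the fourth point determine each other. By \eqref{eq:free},
\begin{equation}\label{eq:cross}
h(\nu)=h(\nu\mid J,\text{ any three of the }\xi^i)=1 .
\end{equation}

Choose a point of $\Sph^n$ within $O(e^{-L})$ of $\xi^0$, as a function of $[\xi^0]_1$, and project stereographically from it. Let $\x,\y,\z\in e^{-L}\Z^n$ be the rounded images of $\xi^1,\xi^2,\xi^3$. Their norms are $\lesssim1$ and their mutual distances are $\gtrsim1$. Projection from $\xi^0$ itself maps the circle to a line and preserves cross-ratios. Hence
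\begin{equation}\label{eq:line}
|\z-(1-\nu)\x-\nu\y|\lesssim e^{-L}.
\end{equation}
Put $\mathcal W=([\xi^0]_1,[\nu]_1)$. By \eqref{eq:cross} and \eqref{eq:line}, conditionally on $\mathcal W$ each of $\x,\y,\z$ has entropy $b$, each pair has entropy $2b$, and each pair determines the third.

\emph{Step 2: small sumsets.} Take $n+1$ copies $(J_i,\x_i,\y_i)$, $0\le i\le n$, of the whole configuration, conditionally independent given $(\mathcal W,\z)$. We argue as in the entropy form of the Balog--Szemer\'edi--Gowers lemma \cite{Tao}. We have
\[
h(\x_0,\x_1,\y_0,\y_1\mid\mathcal W)=h(\z\mid\mathcal W)+2h(\x,\y\mid\mathcal W,\z)=3b .
\]
By \eqref{eq:line}, given $\mathcal W$ the difference $\x_0-\x_1$ is determined by $(\y_0,\y_1)$ as well as by $(\x_0,\x_1)$. Submodularity gives $h(\x_0-\x_1\mid\mathcal W)\le2b+2b-3b$. Hence
\[
h(\x_0-\x_1\mid\mathcal W,\z)\le b=h(\x_0\mid\mathcal W,\z).
\]
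For independent variables $A_0,\dots,A_n$ in an abelian group, the Kaimanovich--Vershik inequality \cite{KV} (see also \cite{Tao}) reads
\[
\mathsf H(A_0+\dots+A_n)-\mathsf H(A_0)\le\sum_{i\ge1}\big(\mathsf H(A_0+A_i)-\mathsf H(A_0)\big).
\]
Applying it conditionally on $(\mathcal W,\z)$ yields
\begin{equation}\label{eq:small}
h(\x_0-\x_1-\dots-\x_n\mid\mathcal W,\z)\le b .
\end{equation}

\emph{Step 3: transversality.} We claim that
\begin{equation}\label{eq:det}
|\det(\x_1-\z,\dots,\x_n-\z)|\gtrsim1 .
\end{equation}
For $1\le i\le n$, choose an affine hyperplane $F_i\subseteq\R^n$ through $\z,\x_1,\dots,\x_{i-1}$, as a function of these points. It is the stereographic image of a subsphere, cut out by a hyperplane $\Sigma_i\subseteq\R^{n+2}$. Let $\xi_i$ be the point $[\xi^1]_1$ of the $i$th copy. Since
\[
h(\xi_i\mid\mathcal W,\z,\x_1,\dots,\x_{i-1})=b=h(\xi_i),
\]
the mutual information $I$ of $\xi_i$ and $\Sigma_i$ is $o(L)$. Fix $0<\varepsilon<1$. Under the product of the two marginal laws, the event $\dist(\xi_i,\Sigma_i)\le e^{-\varepsilon L}$ has probability at most $e^{-\varepsilon''L}$ for some $\varepsilon''>0$, by Proposition \ref{prop:noncon}. By the data processing inequality, its true probability is at most $(I+\log2)/(\varepsilon''L)$, which tends to $0$. Inverse stereographic projection is Lipschitz, so $\dist(\x_i,F_i)\gtrsim1$. This proves \eqref{eq:det}.

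\emph{Step 4: conclusion.} Condition on $\mathcal W,\z,\x_0,J_1,\dots,J_n$. Each $\x_i$ with $i\ge1$ is then confined, up to an error $\lesssim e^{-L}$, to a fixed line through $\z$. By \eqref{eq:det}, the sum $\x_1+\dots+\x_n$ determines all its terms. So \eqref{eq:small} and conditional independence give
\[
b\ge\sum_{i=1}^nh(\x_i\mid\mathcal W,\z,J_i)=n\,h(\xi^1\mid J,\xi^0,\xi^3,\nu).
\]
By \eqref{eq:free} and \eqref{eq:cross}, $h(\xi^1,\nu\mid J,\xi^0,\xi^3)=2$, while $h(\nu)=1$. Hence $b\ge n$.
\end{proof}

\section{Proof of Theorem \ref{thm:equi}}\label{sec:equi}

We may assume that $\mu(f)=0$ and $\cS(f)\le1$. Put $F_L(x)=\int_0^1f(a_Lu_rx)\,dr$. By \eqref{eq:mix},
\begin{equation}\label{eq:L2}
\|F_L\|_2^2\ll\int_0^1\!\!\int_0^1\|u_{e^L(r-r')}\|^{-\delta}\,dr\,dr'\ll e^{-\delta L}.
\end{equation}

Let $H'=H\times\mathrm{SO}(V_0^\perp)$. Its Lie algebra has the complement $\mathfrak v$, of dimension $3(n-1)$, formed by the elements of $\mathfrak g$ that map each of $V_0$, $V_0^\perp$ into the other. For small $\rho>0$ let
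\[
\Omega=\{z\exp Y:\ z\in H',\ \|z-1\|\le\rho,\ Y\in\mathfrak v,\ |Y|\le\rho e^{-L}\}.
\]
Its Haar measure is $\gg\rho^{\dim G}e^{-3(n-1)L}$. We claim that
\begin{equation}\label{eq:stable}
|F_L(\omega x)-F_L(x)|\ll\rho\qquad(\omega\in\Omega).
\end{equation}
For $\exp Y$ this holds because $a_Lu_r$ expands $\mathfrak g$ by $O(e^L)$. For $z$, write $u_rz=pu_{r'}$, where $p=1+O(\rho)$ fixes $\R\e$, $r'=r+O(\rho)$ and $dr'/dr=1+O(\rho)$. Then $a_Lpa_{-L}=1+O(\rho)$, and a change of variable proves the claim.

Put $\kappa_2=\delta/(2\dim G+4)$. We show that there is $k\ge3$ such that, for all $L\ge k$, all $T\ge kL$ and all $f$ as above,
\begin{equation}\label{eq:bad}
E:=\{s:|F_L(\bar g_T\Gamma)|>e^{-\kappa_2L}\}\quad\text{has measure at most }e^{-L/k}.
\end{equation}
Otherwise, choosing a counterexample for each $k$ gives a system $(L,T,E)$. With probability tending to $1$, $\bar g_T$ lies in a set
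\[
\mathcal G=\{g\in G:\|g\|\le e^{o(L)},\ |F_L(g\Gamma)|>e^{-\kappa_2L}\}.
\]
Let $\rho$ be a small constant times $e^{-\kappa_2L}$. By \eqref{eq:stable}, $|F_L|>e^{-\kappa_2L}/2$ on the image of $\Omega\mathcal G$ in $X$. The projection of $\Omega\mathcal G$ to $X$ is at most $e^{o(L)}$-to-one. So by \eqref{eq:L2}, $\Omega\mathcal G$ has Haar measure at most $e^{(2\kappa_2-\delta)L+o(L)}$.

As $g'$ ranges over $\Omega g$, with $g\in\mathcal G$, the space $g'^{-1}V_0$ moves by at most $e^{-L+o(L)}$. Thus elements of $\mathcal G$ whose spaces are further apart than a suitable $e^{-L+o(L)}$ have disjoint sets $\Omega g$. Comparing measures, we find that $[g^{-1}V_0]_1$ takes at most $e^{(3(n-1)-\delta/2)L+o(L)}$ values on $\mathcal G$. Hence $d(0,1)\le3(n-1)-\delta/2$, contrary to Proposition \ref{prop:full}. This proves \eqref{eq:bad}.

Now let $t-\theta$ be large, as we may. Choose $T\in(\log2)\Z$ so that $L=t-T$ satisfies
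\[
\frac{t-\theta}{k+1}-1\le L\le\frac{t-\theta}{k+1}.
\]
Then $T\ge\theta$, $T\ge kL$ and $L\ge k$. By \eqref{eq:markov},
\[
\E[f(a_tg(\cdot)\Gamma)\mid\cD_T]=F_L(\bar g_T\Gamma)+O(e^{-L}).
\]
By \eqref{eq:bad}, this has $L^1$ norm $\ll e^{-\kappa_2L}+e^{-L/k}$. Conditioning further on the coarser partition $\cD_\theta$ does not increase the norm. \qed

\section{Proof of Theorems \ref{thm:lat}, \ref{thm:main} and \ref{thm:Kh}}

\subsection{Reduction to curves}
We use the standard fibering argument. Let $\alpha(x)$ be a local parametrization of $\cM$, with $x$ in an open subset of $\R^m$. Suppose that the derivatives of $(\alpha,1)$ of order at most $l$ span $\R^{n+2}$ at $x_0$. Put $k_i=N+(l+1)^{i-1}$ and $p(s)=(s^{k_1},\dots,s^{k_m})$. If $N$ is large, distinct monomials of degree at most $l$ become distinct powers of $s$ along $p$, and monomials of higher degree become higher powers than all of these. So no nonzero linear form in $(\alpha(x_0+p(s)),1)$ vanishes to infinite order at $s=0$.

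By continuity, for all $x$ near $x_0$ the curve $s\mapsto\alpha(x+p(s))$ is immersed and nondegenerate at every point of a fixed interval $(0,\varepsilon)$. Suppose that Theorem \ref{thm:lat} holds on these curves. By Fubini's theorem, for a.e.\ $s\in(0,\varepsilon)$ it holds at $\alpha(x+p(s))$ for a.e.\ $x$ near $x_0$. Taking $s$ small, we see that it holds a.e.\ near $\alpha(x_0)$.

It is therefore enough to treat an everywhere nondegenerate curve $\alpha:[0,1]\to\Sph^n$ of constant speed $2v$. Choose $k(s)\in\mathrm{SO}(n+1)\subseteq G$ smoothly with $k\alpha=\bm u_{n+1}$ and $k\alpha'=-2v\bm u_1$; for $n=1$ this may require reversing the curve. Write $\Delta=g_0\Lambda_0$. Then $g(s)=k(s)g_0$ is admissible. Put $x(s)=g(s)\Gamma$.

\subsection{Smoothing and correlations}
Put $\psi_*(q)=(1+\log q)^{-2}$. Replacing $\psi$ by $\max(\psi,\psi_*)$ preserves our hypotheses and changes $\Psi$ by $O(1)$. It increases the count by at most the count for $\psi_*$, which is a.e.\ bounded once (i) is proved for $\psi_*$. So we may assume that $\psi\ge\psi_*$.

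Put $\psi_j=\psi(e^j)$ and $t_j=j-\log\psi_j$. The sequence $t_j$ is non-decreasing, and $t_j=j+O(\log j)$. Let
\[
\cR_j=\{q(\beta,1):e^j\le q<e^{j+1},\ |\beta-\bm u_{n+1}|<\psi(q)/q\},
\]
and put $n_j(x)=\#(\Lambda_x\cap\cR_j)$ and $m_j=\mu(n_j)$. By \eqref{eq:sep} the $n_j$ are uniformly bounded, so we may ignore finitely many $j$. By \eqref{eq:volume}, $\psi_{j+1}^n\ll m_j\ll\psi_j^n$ and
\begin{equation}\label{eq:sum}
N_{T,\psi}(\alpha(s);\Delta)=\sum_{j<T}n_j(x(s))+O(1),\qquad\Psi(T)=\sum_{j<T}m_j+O(1).
\end{equation}

Use the coordinates $z=e^{-j}q$ and $y=e^{t_j}(\beta_1,\dots,\beta_n)$. In them $\cR_j=\{1\le z<e,\ |y|<\rho_j(z)\}$ with $\rho_j\le1$ non-increasing. The $\varepsilon$-neighbourhood of its boundary thus has volume $O(\varepsilon)$. So its indicator lies between smooth functions $0\le\chi^-\le\chi^+\le1$, supported in $\{\frac12<z<3,\ |y|<2\}$, with $C^\ell$ norms $O(\varepsilon^{-\ell})$ and $\int(\chi^+-\chi^-)\ll\varepsilon$.

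We have $a_{t_j}q(\beta,1)=\psi_j\hat x$, where $\hat x_+=z(1+\beta_{n+1})$ and $(\hat x_1,\dots,\hat x_n)=zy$. Hence $(z,y)$ are smooth coordinates for $\hat x$ in a fixed compact part of $\mathscr L$, uniformly in $j$. Regard $\chi^\pm$ as functions of the point $\psi_j\hat x$, and let $f_j^\pm(x)$ be their sums over $\Lambda_x$. These sums have a bounded number of nonzero terms. Dilation by $\psi_j$ commutes with $G$ and multiplies $\lambda$ by $\psi_j^n$. Siegel's formula therefore gives
\begin{equation}\label{eq:smooth}
\begin{gathered}
f_j^-\circ a_{t_j}\le n_j\le f_j^+\circ a_{t_j}\ll1,\qquad\mu(f_j^+-f_j^-)\ll\varepsilon\psi_j^n,\\
\cS(f_j^\pm)\ll\varepsilon^{-\ell},\qquad\cS_2(f_j^\pm)\ll\varepsilon^{-\ell}\psi_j^{n/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:cov}
For some $\delta_1>0$, the covariances $C_{ij}=\mu(n_in_j)-m_im_j$ satisfy
\[
|C_{ij}|\ll e^{-\delta_1|j-i|}(\psi_i^n+\psi_j^n).
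\]
\end{lemma}

\begin{proof}
Let $i\le j$. By \eqref{eq:mix} and \eqref{eq:smooth},
\[
|C_{ij}|\ll(\psi_i\psi_j)^{n/2}\big(\varepsilon^{1/2}+\varepsilon^{-2\ell}e^{-\delta(t_j-t_i)}\big).
\]
If $t_j-t_i\ge(j-i)/2$, optimize $\varepsilon$. Otherwise $\psi_i\le e^{-(j-i)/2}\psi_j$, and a constant $\varepsilon$ suffices.
\end{proof}

From now on $f_j^\pm$ is formed with $\varepsilon=j^{-20}$. Put
\[
Z_j(s)=f_j^+(a_{t_j}x(s))-\mu(f_j^+).
\]
By Theorem \ref{thm:equi}, $\int_0^1(f_j^+-f_j^-)(a_{t_j}x(s))\,ds\ll j^{-20}$. So \eqref{eq:sum} gives, for a.e.\ $s$,
\begin{equation}\label{eq:Z}
N_{T,\psi}(\alpha(s);\Delta)-\Psi(T)=\sum_{j<T}Z_j(s)+O_s(1).
\end{equation}

\begin{lemma}\label{lem:mom}
There is $A_1$ such that the following hold for large $i$. The function $Z_i$ is uniformly within $O(i^{-10})$ of a $\cD_{i+A_1\log i}$-measurable function. For $j\ge i$ and $0\le\theta\le i-A_1\log i$,
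\[
\|\E[Z_i\mid\cD_\theta]\|_1\ll i^{-10},\qquad\|\E[Z_iZ_j\mid\cD_\theta]-C_{ij}\|_1\ll j^{-10}.
\]
\end{lemma}

\begin{proof}
The function $Z_i$ has Lipschitz constant at most $i^{O(1)}e^i$, which gives the first claim. The second follows from Theorem \ref{thm:equi}. For the third, let $A_2$ be a large constant.

Suppose that $j-i\ge A_2\log j$, and put $\theta'=j-\frac12A_2\log j$. Then $Z_i$ is uniformly within $j^{-10}$ of a bounded $\cD_{\theta'}$-measurable function. Moreover $\|\E[Z_j\mid\cD_{\theta'}]\|_1\ll j^{-10}$ by Theorem \ref{thm:equi}, and $C_{ij}\ll j^{-10}$ by Lemma \ref{lem:cov}. The claim follows.

Otherwise $j\le2i$, and $Z_iZ_j=\Phi(a_{t_i}x(s))$ for a function $\Phi$ with $\cS(\Phi)\le i^{O(A_2)}$ and $\mu(\Phi)=C_{ij}+O(i^{-20})$. Theorem \ref{thm:equi} gives the claim if $A_1$ is large in terms of $A_2$.
\end{proof}

\subsection{Parts (i) and (ii)}
By \eqref{eq:smooth} and Theorem \ref{thm:equi}, $\int_0^1n_j(x(s))\,ds\le m_j+O(j^{-20})$. This proves (i).

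Lemmas \ref{lem:cov} and \ref{lem:mom} give
\[
\int_0^1\Big(\sum_{i\le j<i'}Z_j\Big)^2ds\ll\sum_{i\le j<i'}\phi_j,\qquad\phi_j=\psi_j^n+j^{-2},
\]
for all $i<i'$. Each $Z_j$ is a non-negative function minus a non-negative constant which is $O(\phi_j)$, and $\phi_j\ll1$. Under these conditions the G\'al--Koksma lemma \cite[Lemma 1.5]{Ha} gives $\sum_{j<T}Z_j\ll\Phi_T^{1/2}\log^{3/2+\varepsilon}\Phi_T$ a.e., where $\Phi_T=\sum_{j<T}\phi_j\asymp\Psi(T)$. With \eqref{eq:Z}, this proves (ii).

\subsection{The variance}
Assume now that $\psi$ decreases to $c\ge0$ and that $\Psi\to\infty$. By \eqref{eq:sep}, if two distinct lattice points with $q\le q'$ both contribute to $\sum_{j\ge i}f_j^+\circ a_{t_j}$, then
\begin{equation}\label{eq:gap}
q'/q\gg\psi_i^{-2}.
\end{equation}

\begin{lemma}\label{lem:var}
There is $\varsigma=\varsigma(c)>0$, with $\varsigma(0)=1$, such that for intervals $\cB$ of integers whose length and first element tend to infinity,
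\[
V_\cB:=\sum_{i,j\in\cB}C_{ij}=\varsigma^2\sum_{j\in\cB}m_j+o\Big(\sum_{j\in\cB}\psi_j^n\Big).
\]
\end{lemma}

\begin{proof}
Let $c=0$. By \eqref{eq:gap}, for large $i$ we have $n_i\in\{0,1\}$, and $n_in_j=0$ for $0<j-i\le\log(1/\psi_i)$. So $C_{ii}=m_i-m_i^2$, and $C_{ij}=-m_im_j$ in that range. Using Lemma \ref{lem:cov} for larger $j$, we get $\sum_{j>i}|C_{ij}|=o(\psi_i^n)$, as required.

Let $c>0$. For $\rho>0$, let $f_\rho(x)$ be the number of points of $\Lambda_x$ in
\[
\{v\in\mathscr L:\ 2\le v_+<2e^\rho,\ v_1^2+\dots+v_n^2<c^2\}.
\]
By Siegel's formula and boundedness, $n_j\circ a_{-j}\to f_1$ in $L^2(\mu)$. Hence $m_j\to\mu(f_1)=\eta_nc^n$, and $C_{j,j+k}$ tends to the covariance $c_k$ of $f_1$ and $f_1\circ a_k$. By Lemma \ref{lem:cov} and dominated convergence, the formula holds with
\[
\varsigma^2=(\eta_nc^n)^{-1}\sum_{k\in\Z}c_k .
\]

Suppose that $\varsigma=0$. We have $f_{\rho+\rho'}=f_\rho+f_{\rho'}\circ a_\rho$, and the $c_k$ decay exponentially. So the variance of $f_\rho$ is bounded, first for integers $\rho$ and then for all $\rho>0$. Also $\mu(f_\rho)=\eta_nc^n\rho$. Choose $\rho$ with $\mu(f_\rho)=1/2$. The ergodic sums of $f_\rho-1/2$ under $a_\rho$ are bounded in $L^2$, so $f_\rho-1/2=\phi\circ a_\rho-\phi$ for some real $\phi\in L^2(\mu)$. As $f_\rho$ is integer-valued, $e^{2\pi\sqrt{-1}\phi}$ is an eigenfunction of $a_\rho$ with eigenvalue $-1$. This contradicts mixing.
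\end{proof}

\subsection{Part (iii)}
Fix a large constant $M$. Cut the large integers into consecutive blocks, alternately long and short. A block beginning at $i$ has $\lceil3MA_1\log i\rceil$ elements if it is long, and $\lceil3A_1\log i\rceil$ if it is short. For such a block $\cB$ put $S_\cB=\sum_{j\in\cB}Z_j$. We first show that
\begin{equation}\label{eq:incr}
\sum_{j\in\cB}|Z_j|\ll_M\log(2+\Psi(i)).
\end{equation}
If $\psi_i^n>i^{-1/2}$, then $\Psi(i)\gg i^{1/2}$ by monotonicity, and the trivial bound $O_M(\log i)$ suffices. Otherwise \eqref{eq:gap} shows that $\sum_{j\in\cB}f_j^+\circ a_{t_j}=O_M(1)$ on all of $X$, and the same bound holds for its mean. This proves \eqref{eq:incr}. In particular we need only consider \eqref{eq:Z} at the ends of blocks.

We treat the two kinds of block separately. If $\cB$ ends at $i'$, let $\mathcal F_\cB$ be generated by $\cD_{i'+A_1\log i'}$. Let $\cB^-$ be the preceding block of the same kind. The variables
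\[
D_\cB=\E[S_\cB\mid\mathcal F_\cB]-\E[S_\cB\mid\mathcal F_{\cB^-}]
\]
are martingale differences, and they obey the bound in \eqref{eq:incr}. The gap between $\cB^-$ and $\cB$ is long enough for Lemma \ref{lem:mom}, which gives
\[
\|D_\cB-S_\cB\|_1+\big\|\E[D_\cB^2\mid\mathcal F_{\cB^-}]-V_\cB\big\|_1\ll_Mi^{-8}.
\]
These errors are summable. So almost surely $\sum S_\cB=\sum D_\cB+O(1)$, and the sum $\mathcal V$ of the conditional variances is $\sum V_\cB+O(1)$.

Each short block follows a block at least $M/2$ times as long. Since $\psi$ is non-increasing, the short blocks up to $T$ contribute $O(\Psi(T)/M)$ to $\sum\psi_j^n$. By Lemma \ref{lem:var}, almost surely for large $T$,
\[
\mathcal V_{\rm long}=\big(\varsigma^2+O(1/M)\big)\Psi(T),\qquad\mathcal V_{\rm short}\le C\,\Psi(T)/M,
\]
with constants independent of $M$.

Stout's theorem \cite{St} states that $\limsup\pm\sum D/\sqrt{2\mathcal V\log\log\mathcal V}=1$ almost surely, provided that $\mathcal V\to\infty$ and the differences have predictable bounds that are $o(\sqrt{\mathcal V/\log\log\mathcal V})$. By \eqref{eq:incr} it applies to the long blocks.

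For the short blocks we use Freedman's inequality \cite{Fr}. If the differences are bounded by $R$, the probability that $|\sum D|\ge a$ at some time when $\mathcal V\le v$ is at most $2\exp(-a^2/(2v+2Ra))$. Apply this to the blocks with $\Psi(i)\le2^k$, taking $v=2C\,2^k/M$, $R=O_M(k)$ and $a=2\sqrt{v\log k}$. The probabilities are summable in $k$. So almost surely the short blocks contribute $O(\sqrt{M^{-1}\Psi\log\log\Psi})$ for large $T$.

By \eqref{eq:Z}, the left side of \eqref{eq:LIL} therefore equals $\varsigma+O(M^{-1/2})$ for a.e.\ $s$. Letting $M\to\infty$ completes the proof of Theorem \ref{thm:lat}. \qed

\subsection{The theorems of the introduction}
Theorem \ref{thm:main} consists of (i) and (iii) for $\Delta=\Lambda_0$.

For Theorem \ref{thm:Kh}, put $\psi(q)=q\varphi(q)$. The series converges exactly when $\Psi$ is bounded. If $\psi(q_0)\ge1$, then $\psi\ge1/2$ on $[q_0/2,q_0]$. So in the case of convergence $\psi$ is bounded, and (i) applies. In the case of divergence, the same observation shows that the integral still diverges for $\min(\psi,1)$, and (ii) applies to this function. \qed

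\end{document}
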